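\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,bm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\bb}{\bm{\beta}}
\newcommand{\ee}{\bm{\eta}}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Mm}{\mathcal M}
\newcommand{\NA}{\overline{\mathrm{NA}}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\begin{document}

\title[MMP for log canonical generalized K\"ahler pairs]{The minimal model program for log canonical generalized K\"ahler pairs}
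\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that flips exist for log canonical generalized pairs on compact K\"ahler spaces of any dimension. The nef part may be transcendental, and the space need not be projective, $\Qq$-factorial or of klt type. The minimal model program can be run for all such pairs. Every such program terminates when the nef part contains a K\"ahler class, and a pair whose class is not pseudo-effective has a Mori fiber space. The termination theorem also applies to projective generalized pairs that are not NQC.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper a \emph{variety} is a normal irreducible compact K\"ahler space.

\subsection*{Background}

Generalized pairs were introduced by Birkar and Zhang \cite{BZ16}. In the algebraic category, the cone and contraction theorems for log canonical (lc) generalized pairs were proved in \cite{CHLX23}. Hu and Liu \cite{HL26} completed the construction of their minimal model program (MMP) by proving that flips exist with no NQC or $\Qq$-factoriality assumption.

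On a K\"ahler space, the nef part of a generalized pair $(X,B,\bb)$ is a nef $(1,1)$-class on a resolution \cite{DHY23}. For klt pairs of this kind, Hacon and Xie \cite{HX26} established the MMP, building on \cite{HP24,Ou25,HLX26}. The introduction of \cite{HL26} asks whether the lc theory extends to transcendental nef parts, first for projective morphisms between compact K\"ahler varieties and then for the full transcendental MMP. Perturbation does not reduce this to the klt case, since the underlying space may have non-rational singularities.

\subsection*{Main results}

We construct the lc K\"ahler MMP in every dimension. The main point is the existence of flips.

\begin{thm}\label{thm: flip}
Let $(X,B,\bb)$ be an lc generalized pair and $f:X\to Z$ a bimeromorphic morphism of varieties such that $-(K_X+B+\bb_X)$ is K\"ahler over $Z$. Then there is a small bimeromorphic morphism of varieties $f^+:X^+\to Z$ such that $(X^+,B^+,\bb)$ is an lc generalized pair and $K_{X^+}+B^++\bb_{X^+}$ is K\"ahler over $Z$. Here $B^+$ is the transform of $B$.
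\end{thm}

The morphism $f$ is not assumed to be projective or extremal. We write $\NA(X)$ for the dual of the nef cone.

\begin{thm}\label{thm: mmp}
Let $(X,B,\bb)$ be an lc generalized pair of dimension $n$, and put $D=K_X+B+\bb_X$.
\begin{enumerate}
\item For every K\"ahler class $\omega$ there are finitely many rational curves $C_j$ with $0<-D\cdot C_j\le 2n$ such that $\NA(X)=\NA(X)_{D+\omega\ge0}+\sum\Rr_{\ge0}[C_j]$.
\item For every $D$-negative extremal ray $R$ there is a Moishezon contraction $f:X\to Z$ onto a variety which contracts exactly the curves in $R$. The class $-D$ is K\"ahler over $Z$, and $f^*H^{1,1}(Z)=R^\perp$.
\item One can run a $D$-MMP, with an arbitrary choice of negative extremal ray at each step.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm: term}
Let $(X,B,\bb)$ be an lc generalized pair, $\omega$ a K\"ahler class on $X$, and $D=K_X+B+\bb_X+\omega$. Then every $D$-MMP terminates. If $D$ is pseudo-effective, its transform on the last model is semi-ample. Otherwise the program ends with a Mori fiber space.
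\end{thm}

\begin{cor}\label{cor: mfs}
Let $(X,B,\bb)$ be an lc generalized pair such that $K_X+B+\bb_X$ is not pseudo-effective. Then one can run its MMP with scaling of any K\"ahler class, and it ends with a Mori fiber space.
\end{cor}

Versions over a variety $U$ follow by adding a large multiple of a K\"ahler class of $U$. The proof of Theorem \ref{thm: term} also applies to the steps constructed in \cite{HL26}. Thus every $(K_X+B+\mathbf M_X+A)$-MMP terminates when $(X,B,\mathbf M)$ is a projective lc generalized pair, possibly not NQC, and $A$ is ample. We do not treat non-compact bases, which are allowed in \cite{HL26}. We make no claim about termination for pseudo-effective pairs without a K\"ahler summand.

\subsection*{State of the art}

The table lists the closest earlier results. Its last column concerns pairs with an ample or K\"ahler summand.

\begin{center}\small
\begin{tabular}{|c|c|c|c|}
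\hline
&Cone, contraction&Flips&Termination\\ \hline
Projective lc&\cite{CHLX23}&\cite{HL26}&ordinary pairs: \cite{Has26,HH26}\\
&&&NQC, with scaling: \cite{TX24}\\ \hline
K\"ahler klt&\cite{HP24,HX26}&see \cite{HX26}&with scaling: \cite{HX26}\\ \hline
K\"ahler lc&Theorem \ref{thm: mmp}&Theorem \ref{thm: flip}&every MMP: Theorem \ref{thm: term}\\ \hline
\end{tabular}
\end{center}

For K\"ahler pairs with no nef part, minimal models and termination with scaling are studied in \cite{HW26,HuL26}. We do not use those results. Our main inputs are the klt theorems of \cite{HX26} and the canonical bundle formula of \cite{HP24}, recalled as Theorems \ref{thm: hx} and \ref{thm: hp}.

\subsection*{Strategy and intermediate results}

Flips are deduced from the following K\"ahler counterpart of \cite[Theorem 1.1]{Bir12} and \cite[Theorem 1.3]{HL26}. A b-class $\ee$ on $Y$ is \emph{semi-ample} if it is the pullback of a K\"ahler class under a meromorphic map from $Y$ to a variety.

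\begin{thm}\label{thm: cy}
Let $f:Y\to Z$ be a Moishezon contraction of varieties and $(Y,B,\bb)$ an lc generalized pair such that $L=K_Y+B+\bb_Y$ is pseudo-effective over $Z$. Assume that $(Y,B+C,\bb+\ee)$ is an lc generalized pair whose class is pulled back from $Z$, where $C\ge0$ and $\ee$ is semi-ample.

Then there are a bimeromorphic morphism of varieties $T\to Z$, a class $L_T$ which is K\"ahler over $Z$, and a resolution $p:W\to Y$ with a morphism $g:W\to T$ over $Z$, such that
\begin{equation}\label{eq: dec}
p^*L=g^*L_T+N.
\end{equation}
Here $N\ge0$ is a vertical divisor, and every prime divisor of $T$ is dominated by the transform of a prime divisor of $Y$ which is not a component of $N$.
\end{thm}

Contractions come from the next statement.

\begin{thm}\label{thm: bpf}
Let $(X,B,\bb)$ be an lc generalized pair and $\omega$ a K\"ahler class on $X$. If $K_X+B+\bb_X+\omega$ is nef, then it is semi-ample, and its contraction is Moishezon.
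\end{thm}

\subsection*{Sketch of the proof}

As in \cite{Bir12,HX13,HL26}, we obtain a minimal model by special termination and prove that it is good by gluing along lc strata. In \cite{HL26} both parts rest on decompositions of the log canonical class into $\Qq$-divisors. A transcendental class has no such decomposition, and we replace it in three ways.

\smallskip\noindent\emph{(a) Coefficients as degrees of curves.}
Special termination \cite{Fuj07} needs a finiteness statement for the coefficients given by adjunction. As in \cite[Section 6]{HL26}, the relevant local index $m$ is bounded. We show that a transcendental class contributes $1/m$ times its degree on an effective $1$-cycle, and that this cycle has bounded degree on a fixed K\"ahler space (Lemma \ref{lem: difficulty}).

\smallskip\noindent\emph{(b) Gluing of potentials.}
We glue the contractions of the strata in the manner of Koll\'ar \cite{Kol13} and Hacon--Xu \cite{HX13}, carrying local potentials in place of sections. To pass from the boundary to the whole space we combine the reduction in \cite[Theorem 1.7]{Bir12} with Fujiki's blowing-down theorem. A related extension result for NQC classes is \cite[Theorem 1.6]{HX26}.

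\smallskip\noindent\emph{(c) Termination away from the boundary.}
We need termination of arbitrary klt programs with big nef part. In the projective case this is a theorem of Hashizume \cite{Has26}. We adapt his strategy, together with the Cartier index bound of Han--Qi--Zhuang \cite{HQZ25}. The induction on finite covers of lc centers in the proof of Theorem \ref{thm: term} parallels that of Hu--Huang \cite{HH26}, with (a) in place of the ACC for lc thresholds.

\subsection*{Structure of the paper}

Sections \ref{sec: pre} and \ref{sec: models} contain preliminaries and the construction of auxiliary models. Section \ref{sec: klt} treats klt termination, Section \ref{sec: special} special termination, and Section \ref{sec: glue} gluing. Theorems \ref{thm: cy} and \ref{thm: bpf} are proved in Section \ref{sec: proof}, and the main results in Section \ref{sec: main}.

\section{Preliminaries}\label{sec: pre}

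We use the terminology of \cite{KM98}; see \cite{Fuj22} for the analytic versions of the standard local results. Divisors have real coefficients. We often omit pullbacks from the notation.

\subsection{Classes}

Let $X$ be a reduced compact complex space and $\Hh_X$ the sheaf of real parts of holomorphic functions. We call its sections \emph{pluriharmonic} and put $H^{1,1}(X)=H^1(X,\Hh_X)$. A class is represented by a form $\theta$ with smooth local \emph{potentials}, which are determined up to $\Hh_X$.

A class on a variety is nef if it is a limit of K\"ahler classes. This can be tested after a surjective pullback \cite[Lemma 2.38]{DHP24}. Bigness, pseudo-effectivity and volume are computed on a resolution. A class is K\"ahler, nef or pseudo-effective \emph{over $T$} if it becomes so after adding a class from $T$. The symbol $\equiv_T$ means equality modulo classes from $T$. On a variety, effective $1$-cycles of bounded degree have only finitely many classes \cite{Fjk78}.

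We write $\sigma_E(\alpha)$ for the minimal multiplicity of a pseudo-effective class along a prime divisor $E$ over $X$ \cite{Bou04}. If $q$ is a resolution and $N\ge0$ is $q$-exceptional, then every positive current in $q^*\alpha+N$ dominates $N$, and $\sigma_E(q^*\alpha+N)=\sigma_E(\alpha)+\mult_EN$.

A morphism is \emph{Moishezon} if it is bimeromorphic over its target to a projective morphism. A \emph{contraction} is a proper morphism $h:X\to T$ with $h_*\Oo_X=\Oo_T$. A class $L$ is \emph{semi-ample} if it is the pullback of a K\"ahler class by a morphism of compact spaces. After Stein factorization this morphism is \emph{the contraction of $L$}. If $\omega$ is K\"ahler, it contracts an irreducible subspace $G$ exactly when $L\cdot\omega^{\dim G-1}\cdot G=0$. We call such subspaces, and their unions, \emph{null}.

A contraction $h:X\to T$ has the following properties.
\begin{itemize}
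\item[(D1)] $h_*\Hh_X=\Hh_T$. Indeed, a pluriharmonic function is constant on a fiber, and its local conjugates glue once they are normalized to vanish there. By the Leray sequence, $h^*$ is injective on $H^{1,1}$, and its image consists of the classes having a potential near each fiber.
\item[(D2)] A class $L$ on $T$ is semi-ample if $h^*L$ is. This follows from rigidity and (D1).
\item[(D3)] If $R^1h_*\Oo_X=0$, then a $\Qq$-line bundle whose class comes from $T$ descends to $T$. Indeed, it is torsion near each fiber by the exponential sequence.
\item[(D4)] If $X$ and $T$ are smooth and a divisor $E\ge0$ has class $h^*\xi$, then $E=h^*E'$ for a divisor $E'$ of class $\xi$. Indeed, the potential of the current $[E]$ is constant on the fibers, so this current descends.
\end{itemize}

The next lemma is P\u aun's patching argument; compare \cite[Proposition 3.3]{DP04}.

\begin{lem}\label{lem: kahler}
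Let $Z$ be a reduced compact space and $\alpha=[\theta]\in H^{1,1}(Z)$. Then $\alpha$ is K\"ahler in each of the following cases.
\begin{enumerate}
\item It is K\"ahler on an analytic subset $Z'$, and there is a smooth strictly $\theta$-psh function $\varphi$ on $Z\setminus Z'$ which tends to $-\infty$ along $Z'$.
\item Its pullback by a finite surjective morphism $\nu$ is K\"ahler.
\end{enumerate}
\end{lem}
\begin{proof}
(1) A smooth strictly $\theta$-psh function on $Z'$ extends to such a function $\psi$ near $Z'$. Take a regularized maximum of $\varphi$ and $\psi-c$ with $c\gg0$.

(2) Choose a nowhere dense $Z'$ outside of which $\nu$ is a covering of manifolds. By induction on the dimension, $\alpha|_{Z'}$ is K\"ahler. Add to a K\"ahler potential of $\nu^*\theta$ a small quasi-psh function with logarithmic poles along $\nu^{-1}(Z')$. Average over the sheets and apply (1).
\end{proof}

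\subsection{Generalized pairs}

A \emph{generalized pair} $(X,B,\bb)$, or simply a \emph{pair}, consists of a variety $X$, a log resolution $p:W\to X$, a divisor $B_W$ with simple normal crossing support and a nef class $\bb_W$, such that $B=p_*B_W\ge0$ and
\[
K_W+B_W+\bb_W=p^*D\quad\text{for some }D\in H^{1,1}(X).
\]
These data are pulled back to higher resolutions. We call $D=K_X+B+\bb_X$ \emph{the class of the pair}. The \emph{log} discrepancy of a divisor $E$ is $a(E)=1-\mult_EB_W$, and $A_X(E)$ denotes that of $(X,0,0)$. The terms lc, klt, lc center and crepant have their usual meaning. We say that $\bb$ is \emph{big} if $\bb_W$ is big. The pair is \emph{polarized} if $\bb-\overline\omega$ is nef for some K\"ahler class $\omega$ on $X$, where $\overline\omega$ is the b-class defined by $\omega$.

If $\bb$ is big, then on a suitable $W$ we can write
\begin{equation}\label{eq: kodaira}
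\bb_W=\kappa+F,
\end{equation}
where $\kappa$ is K\"ahler and $F\ge0$ is arbitrarily small with fixed support.

\begin{lem}\label{lem: vanishing}
Let $h:X\to T$ be a contraction of varieties and $(X,B,\bb)$ a pair whose class comes from $T$. Assume that $\bb$ is big or that $h$ is bimeromorphic. On a sufficiently high log resolution write $\lfloor B_W\rfloor=W_1-G$, where $W_1,G\ge0$ have no common component. Then $q:W\to T$ is projective, $R^iq_*\Oo_W(-\lfloor B_W\rfloor)=0$ for $i>0$, and
\[
0\to q_*\Oo_W(-\lfloor B_W\rfloor)\to\Oo_T\to q_*\Oo_{W_1}\to0
\]
is exact.
\end{lem}
\begin{proof}
In the second case we make $\bb$ big by adding a K\"ahler class of $T$. Use \eqref{eq: kodaira} with $\lfloor B_W+F\rfloor=\lfloor B_W\rfloor$. The $\Rr$-line bundle $-(K_W+B_W+F)$ is K\"ahler over $T$, so $q$ is projective. Kawamata--Viehweg vanishing \cite[Theorem 3.7]{Nak87} gives the second claim. Hence $\Oo_T=q_*\Oo_W(G)$ surjects onto $q_*\Oo_{W_1}(G)$, which contains $q_*\Oo_{W_1}$.
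\end{proof}

In particular, the non-klt locus has connected fibers over $T$, and $R^ih_*\Oo_X=0$ for $i>0$ if the pair is klt. Taking $h=\mathrm{id}$, we see that the non-klt locus of an lc pair is weakly normal.

\begin{defn}\label{defn: step}
Let $D\in H^{1,1}(X)$. A \emph{$D$-step} consists of bimeromorphic morphisms of varieties $X\to Z\leftarrow X^+$ and a class $D^+$ on $X^+$. We require that $-D$ and $D^+$ be K\"ahler over $Z$, and that on a common resolution $D-D^+$ be the class of a divisor $E\ne0$ which is exceptional over $X^+$. The \emph{center} of the step is the set of points of $Z$ over which one of the two morphisms is not an isomorphism.
\end{defn}

By the negativity lemma, $E\ge0$ and $\Supp E$ is the preimage of the center. So $X^+\to Z$ is small. A pair with class $D$ induces a pair with class $D^+$, and log discrepancies increase by the coefficients of $E$.

\subsection{The klt minimal model program}

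A variety is \emph{strongly $\Qq$-factorial} if every reflexive sheaf of rank one is a $\Qq$-line bundle.

\begin{thm}[{\cite[Theorems 1.2--1.5, Corollary 1.8]{HX26}}]\label{thm: hx}
Let $(Y,B,\bb)$ be a klt pair of dimension $n$ with class $L$.
\begin{enumerate}
\item Every $L$-negative extremal ray of $\NA(Y)$ is spanned by a rational curve $C$ with $-L\cdot C\le2n$. If $\bb$ is big, there are finitely many such rays.
\item If $\bb$ is big and $L$ is nef, then $L$ is semi-ample.
\item If $Y$ is strongly $\Qq$-factorial, then contractions and flips of $L$-negative extremal rays exist, and the MMP stays among strongly $\Qq$-factorial varieties. If moreover $\bb$ is big, the MMP with scaling of a K\"ahler class terminates.
\end{enumerate}
\end{thm}

In this paper $Y$ is called \emph{$\Qq$-factorial} if it is strongly $\Qq$-factorial and, for a resolution $W\to Y$, the space $H^{1,1}(W)$ is spanned by $H^{1,1}(Y)$ and the exceptional divisors. Every b-class then has a trace in $H^{1,1}(Y)$.

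Manifolds are $\Qq$-factorial, and the property passes to the steps of an MMP and to the bases of Mori fiber spaces. To see this, let $\pi:Y\to T$ contract the ray $R$. The supporting classes of $R$ form an open subset of $R^\perp$ and all have contraction $\pi$, so $\pi^*H^{1,1}(T)=R^\perp$. This settles flips and divisorial contractions. If $\pi$ is of fiber type, pull back a reflexive sheaf on $T$, or a K\"ahler class on a resolution of $T$. Its trace on $Y$ is trivial on a general fiber, hence on $R$. Now apply (D3) or (D4).

We use three consequences of Theorem \ref{thm: hx}. In each, $Y$ is $\Qq$-factorial and klt.
\begin{itemize}
\item[(M1)] The class of a klt pair with big nef part is the class of a polarized klt pair, by \eqref{eq: kodaira}. So is $L+H$, when $L$ is the class of an lc pair on $Y$ and $H$ is K\"ahler. Hence one can run an $L$-MMP with scaling of $H$, and if it is infinite, the scaling numbers tend to $0$.
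\item[(M2)] Let $C$ be a curve of minimal degree in an extremal ray. Then $L\cdot C\ge-2n$ for the class $L$ of every lc pair on $Y$.
\item[(M3)] Given $Y\to T$, let $\omega_T$ be a K\"ahler class of degree $>2n$ on all curves. Every step of an $(L+\omega_T)$-MMP is over $T$. This is how we run an MMP over $T$.
\end{itemize}

\subsection{Strata}

An lc pair is \emph{dlt} if some log resolution as above is an isomorphism over the general point of every lc center. The MMP preserves this property. Let $(Y,B,\bb)$ be $\Qq$-factorial and dlt with class $L$. Then $(Y,\lfloor B\rfloor)$ is dlt in the usual sense, and $(Y,B-\lfloor B\rfloor,\bb)$ is klt. The lc centers are the components of intersections of components of $\lfloor B\rfloor$. They are normal, and we call them \emph{strata}. We do not count $Y$ as a stratum.

Adjunction on the resolution gives a dlt pair $(S,B_S,\bb|_S)$ with class $L|_S$ on each stratum. Its lc centers are the smaller strata. By the negativity lemma, $B_S$ is at least the different of $(Y,\lfloor B\rfloor)$. A meromorphic map from $Y$ can be restricted successively along a flag of strata. Hence the restriction of a Moishezon morphism to a stratum is Moishezon.

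\begin{lem}\label{lem: cover}
Let $P$ be a prime divisor on a stratum $S$, and suppose that $P$ is not a stratum. Near a general point of $P$ there is a finite cover $\widetilde Y\to Y$, \'etale over the smooth locus, such that $\widetilde Y$ and the preimage $\widetilde S$ of $S$ are smooth. Let $m$ be the ramification index of $\widetilde S\to S$ along $P$. Then $\mult_PB_S\ge1-\frac1m$, and $\mult_P(G|_S)\in\frac1m\Zz$ for every prime divisor $G\not\supset S$ on $Y$.
\end{lem}
\begin{proof}
Take the index one covers of the components of $\lfloor B\rfloor$ which contain $S$. The pullback of $(Y,\lfloor B\rfloor)$ is dlt and these components become Cartier. Their successive intersections are generically reduced Cartier divisors on normal spaces, so they are reduced, hence normal. Thus $\widetilde S$ is a complete intersection which is smooth at a general point over $P$, and $\widetilde Y$ is smooth there. The ramification formula shows that the different has coefficient $1-\frac1m$. The last claim holds because $G$ becomes Cartier on $\widetilde Y$.
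\end{proof}

\section{Models}\label{sec: models}

\subsection{Contracting a divisor}

The next two lemmas are K\"ahler forms of the results on very exceptional divisors in \cite[Section 3]{Bir12}. For a contraction $g:W\to T$ and a divisor $E\ge0$, consider the condition
\begin{equation}\label{eq: ve}
\text{every prime divisor of $T$ is the image of a prime divisor not contained in $E$.}
\end{equation}

\begin{lem}\label{lem: zariski}
Assume that $W$ is $\Qq$-factorial, $E$ is vertical, and \eqref{eq: ve} holds. Let $\vartheta$ be the pullback of a K\"ahler class of $T$. If $E+\vartheta$ is pseudo-effective on every prime divisor, then $E=0$.
\end{lem}
\begin{proof}
Suppose $E\ne0$. Put $n=\dim W$ and $k=\dim g(E)$, so $k\le n-2$. Choose a K\"ahler class $\omega$ on $W$. By the Hodge index theorem, the form $\langle a,b\rangle=a\cdot b\cdot\vartheta^k\cdot\omega^{n-k-2}$ has exactly one positive direction. Both $E$ and $\vartheta$ have non-negative square and positive product with $\omega$, and $\langle E,\vartheta\rangle=0$. So they are isotropic and proportional modulo the kernel of the form.

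It follows that $k=\dim T-1$ and $\langle E,G\rangle=0$ for every vertical divisor $G$. By \eqref{eq: ve} and the connectedness of the fibers, some vertical prime divisor $G\not\subset\Supp E$ meets $E$ over a divisor of $T$. Then $\langle E,G\rangle>0$, a contradiction.
\end{proof}

\begin{lem}\label{lem: contract}
Let $(W,\Theta,\bb)$ be a $\Qq$-factorial dlt pair whose class is $\equiv_TE$, where $E\ge0$ satisfies \eqref{eq: ve}. Assume that, over a dense Zariski open subset of $T$, the morphism $g$ factors through a bimeromorphic morphism for which $E$ is exceptional. Then a finite MMP over $T$ contracts exactly the components of $E$, and it is an isomorphism outside $\Supp E$.
\end{lem}
\begin{proof}
We may assume that the class is $E+\vartheta$, with $\vartheta$ the pullback of a large K\"ahler class. Run the MMP with scaling. All its rays are $E$-negative. By (M1) we reach a model on which $E+\vartheta$ is a limit of classes that are nef on small modifications. Thus $\sigma_P(E+\vartheta)=0$ for every divisor $P$ which survives.

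On a general fiber of $g$ the divisor $E$ is exceptional. Restricting currents to fibers shows that $\sigma_P(E+\vartheta)>0$ for every horizontal component $P$ of $E$. So what remains of $E$ is vertical, and it is zero by Lemma \ref{lem: zariski}.
\end{proof}

Apply the lemma to a log resolution $W\to X$ of an lc pair, with $\Theta=B_W^{\ge0}$ and $T=X$. We obtain a crepant $\Qq$-factorial dlt pair over $X$, which we call a \emph{dlt model}. Its prime divisors are the divisors of $W$ with log discrepancy at most $1$.

\subsection{The canonical bundle formula}

Let $f:Y\to Z$ be a contraction of varieties and $(Y,\Delta,\bb)$ an lc pair with class $f^*\gamma$. For a prime divisor $P$ over $Z$, put
\[
t_P=\min_Q\frac{a(Q)}{\mult_Qf^*P},
\]
where $Q$ runs through the divisors over $Y$ which dominate $P$. By flattening, every vertical divisor over $Y$ dominates some $P$.

\begin{thm}[{\cite[Theorem 0.3 and Section 1.1]{HP24}}]\label{thm: hp}
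If $f$ is projective, there is an lc pair $(Z,\Delta_Z,\bb^Z)$ with class $\gamma$ whose log discrepancies are the numbers $t_P$.
\end{thm}

The non-klt locus of this pair is the union of the images of the vertical lc centers.

\begin{lem}\label{lem: cbf}
Theorem \ref{thm: hp} also holds when $f$ is Moishezon. Moreover, if $\ee$ is a nef b-class on $Z$ and $\bb-f^*\ee$ is nef, then $\bb^Z-\ee$ is nef.
\end{lem}
\begin{proof}
Take a log resolution $W$ carrying a line bundle $H$ which is ample over $Z$. By Lemma \ref{lem: contract}, an MMP for $(W,\Delta_W^{\ge0},\bb)$ over $Z$ contracts the negative part of $\Delta_W$. It remains an MMP after $\epsilon H$ is added to the class. By (M1), on its output $\epsilon H$ is equivalent over $Z$ to the class of a klt pair with big nef part. Continue with an MMP for this class over $Z$, and take the contraction given by Theorem \ref{thm: hx}(2). The result is bimeromorphic to $W$, and it is projective over $Z$ by (D3). It carries a pair crepant to $(Y,\Delta,\bb)$, with the same numbers $t_P$. This proves the first claim.

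For the second, take a log resolution $(Z',\Delta')$ of $(Z,\Delta_Z,\bb^Z)$ on which $\ee$ descends. We may assume that a reduced simple normal crossing divisor $\Sigma$ contains $\Supp\Delta'$, the exceptional locus, and the preimages of the images of all vertical components of $\Delta$. On a sufficiently high log resolution $g:W\to Z'$, put $\Theta=\Delta_W+g^*(\Sigma-\Delta')$. Then
\[
K_W+\Theta+(\bb-f^*\ee)_W=g^*\big(K_{Z'}+\Sigma+(\bb^Z-\ee)_{Z'}\big).
\]
The thresholds of $\Theta$ are the log discrepancies of $(Z',\Sigma)$. Hence $\Theta$ has coefficients at most $1$, and it has a component of coefficient $1$ over each component of $\Sigma$. Any other prime divisor of $Z'$ is dominated by a divisor of $Y$ with coefficient $0$. So Lemma \ref{lem: contract} contracts the negative part of $\Theta$ over $Z'$. Apply the first claim to the resulting lc pair. Its nef part on $Z'$ is $\bb^Z-\ee$.
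\end{proof}

\section{Termination for klt pairs with big nef part}\label{sec: klt}

Let $Y$ be $\Qq$-factorial of dimension $n$ and $\kappa$ a big class on $Y$. For a prime divisor $E$ on a resolution, let $\tau_E(\kappa)$ be the largest $t$ such that $\kappa-tE$ is pseudo-effective. Consider the condition
\begin{equation}\label{eq: dagger}
A_Y(E)\ge\tau_E(\kappa)\quad\text{for all }E.
\end{equation}
It implies that $Y$ is klt. A \emph{small model} of $Y$ is a $\Qq$-factorial variety $Y'$ with a map $Y\dashrightarrow Y'$ which is an isomorphism in codimension one. Taking traces identifies $H^{1,1}(Y)$ with $H^{1,1}(Y')$ and preserves volumes. By the negativity lemma, two small models with a common K\"ahler class coincide. Let $\Mm(Y,\kappa)$ be the set of small models $Y'$ such that $(Y',\kappa_{Y'})$ satisfies \eqref{eq: dagger}.

\subsection{Cartier indices}

In the projective case, the next bound follows from the finite degree formula for local volumes \cite{XZ21}, as in \cite{HQZ25}. For analytic germs we give a direct proof. It is an equivariant version of the degeneration used in \cite{LX19}.

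\begin{lem}\label{lem: index}
Assume \eqref{eq: dagger}. Then every $\Qq$-Cartier Weil divisor on a germ $(Y,y)$ has Cartier index $r\le n^n/\vol(\kappa)$.
\end{lem}
\begin{proof}
Let $\mathfrak a$ be an $\mathfrak m_y$-primary ideal. On a log resolution write $\mathfrak a\Oo=\Oo(-F)$ with $F=\sum m_jF_j$. The derivative of the volume at a big class in the direction of a divisor is $n$ times the numerical restricted volume along that divisor \cite{WN24,Vu23}. The restricted volume is at most the volume of the restricted class, and $\kappa|_{F_j}=0$. Hence
\[
-\tfrac{d}{dt}\vol(\kappa-tF)\le nt^{n-1}\sum m_j(-F)^{n-1}\cdot F_j=nt^{n-1}e(\mathfrak a).
\]
By \eqref{eq: dagger}, the volume reaches $0$ at some $t\le\lct(\mathfrak a)$. Therefore
\begin{equation}\label{eq: vol}
\vol(\kappa)\le\lct(\mathfrak a)^ne(\mathfrak a).
\end{equation}

Let $(\widetilde Y,\tilde y)$ be the index one cover of the divisor, and let $\mathsf g$ generate its Galois group. Take an equivariant resolution whose reduced fiber $G$ over $\tilde y$ is a projective simple normal crossing divisor. Since $\widetilde Y$ has rational singularities, $H^i(G,\Oo_G)=0$ for $i>0$ \cite[Lemma 1.2]{Nam01}. So $\mathsf g$ has a fixed point on $G$, by the holomorphic Lefschetz formula \cite{BFQ79}. Linearize the action at that point and take a general arc whose coordinates are eigenfunctions. This gives an arc $c(t)$ in $\widetilde Y$ with $c(0)=\tilde y$ and $\mathsf g\,c(t)=c(e^{2\pi i/r}t)$, such that $c(t)$ is a smooth point for $t\ne0$.

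Let $\mathfrak b_k$ be the flat limit of $\mathfrak m_{c(t)}^k$ as $t\to0$. These ideals are $\mathsf g$-invariant, satisfy $\mathfrak b_k\mathfrak b_l\subset\mathfrak b_{k+l}$, and have colength $\binom{k+n-1}{n}$. Inversion of adjunction gives $\lct(\mathfrak b_k)\le n/k$. The volume of a graded family equals its asymptotic multiplicity \cite{Cut13}, so $e(\mathfrak b_k)/k^n\to1$.

Choose eigenfunctions $u_j$ generating $\mathfrak b_k$, and let $\mathfrak a_k=(u_j^r)\subset\Oo_{Y,y}$. Then $\lct(\mathfrak a_k)=\lct(\mathfrak b_k)/r$ and $e(\mathfrak a_k)=r^{n-1}e(\mathfrak b_k)$. Apply \eqref{eq: vol} and let $k\to\infty$.
\end{proof}

\begin{lem}\label{lem: lattice}
There are a discrete subgroup $\Lambda\subset H^{1,1}(Y)^*$, independent of $\kappa$, and an integer $r>0$ such that every curve on every $Y'\in\Mm(Y,\kappa)$ has its class in $\frac1r\Lambda$.
\end{lem}
\begin{proof}
Fix a resolution $W\to Y$. The traces of the $(1,1)$-parts of the classes $u\in H^2(W,\Zz)$ span $H^{1,1}(Y)$. Let $\Lambda$ consist of the functionals which are integral on all of them. Let $r$ be divisible by all the indices allowed by Lemma \ref{lem: index}.

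Take a projective resolution $q:W'\to Y'$ which dominates $W$, and write $u^{1,1}+\sum a_jE_j=q^*\xi$ with $E_j$ exceptional. The $a_j$ are determined by intersection with contracted curves, so they are rational. Since $Y'$ has rational singularities, $R^1q_*\Zz=0$ and $R^1q_*\Oo^*=R^2q_*\Zz$. So near a fiber $u$ is the class of a line bundle $\mathcal L$, and the numerically trivial $\Qq$-line bundle $\mathcal L+\sum a_jE_j$ is torsion there.

The image of $\mathcal L$ on $Y'$ is therefore $\Qq$-Cartier, and its index divides $r$. Hence $ra_j\in\Zz$, and $ru+\sum ra_jE_j$ vanishes in $R^2q_*\Zz$. By the Leray sequence this class comes from $H^2(Y',\Zz)$. Since $u-u^{1,1}$ vanishes on curves, $r\xi\cdot C\in\Zz$ for every curve $C\subset Y'$.
\end{proof}

\subsection{Finiteness of models}

The use of programs of bounded length, and the induction on the bases of Mori fiber spaces, follow \cite{Has26}.

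\begin{prop}\label{prop: finite}
The set $\Mm=\Mm(Y,\kappa)$ is finite.
\end{prop}
\begin{proof}
We use induction on $\dim H^{1,1}(Y)$. Subtracting a pseudo-effective class from $\kappa$ can only enlarge $\Mm$. So we may assume that $\kappa$ is K\"ahler on $Y$ and that $L=K_Y+\kappa$ vanishes on no nonzero element of $\Lambda$.

On a common resolution of $Y$ and a small model $Y'$ we have $\kappa_{Y'}=\kappa+G$, with $G\ge0$ exceptional. Thus $\tau_E(\kappa_{Y'})=\tau_E(\kappa)+\mult_EG$, and
\begin{equation}\label{eq: member}
Y'\in\Mm\iff a(E;Y',0,\overline\kappa)\ge\tau_E(\kappa)\ \text{ for all }E.
\end{equation}
So $(Y',0,\overline\kappa)$ is klt for $Y'\in\Mm$, and $\Mm$ is closed under $L$-flips. Note also that $\kappa\cdot R\ge0$ if the curves of a ray $R$ cover a divisor.

\step{1} \emph{The $L$-negative extremal rays of all $Y'\in\Mm$ form a finite set $\mathcal R$ of rays in $H^{1,1}(Y)^*$.}

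Let $C$ be a curve of minimal degree in such a ray, and write $K=K_{Y'}$. Let $\kappa'$ range over the open set of classes for which $\kappa'$ and $\kappa-\kappa'$ are K\"ahler on $Y$. By (M2), applied to $K+\kappa'$ and $K+\kappa-\kappa'$,
\[
\kappa\cdot C-2n<\kappa'\cdot C<2n.
\]
If $\kappa\cdot C\ge-4n$, then $|\kappa'\cdot C|\le6n$. Otherwise the ray is small. In that case $L\cdot C\ge-2n$ gives $K\cdot C\ge\frac12|\kappa\cdot C|$, so $|\kappa'\cdot C|\le3K\cdot C$. A flipped curve $C^+$ of minimal degree has class a negative multiple of $[C]$. Hence $|\kappa'\cdot C^+|\le-3K\cdot C^+\le6n$, by (M2) on the flip.

In both cases the line spanned by the ray contains a nonzero point of $\frac1r\Lambda$ in a fixed bounded set. This proves the claim.

\step{2} Call a member of $\Mm$ \emph{final} if $L$ is nef on it or it has an $L$-negative extremal ray which is not small. \emph{It suffices to show that there are finitely many final models.}

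Take a general K\"ahler class $\xi$ on $Y'\in\Mm$. The segment from $\xi$ to $L$ meets the distinct hyperplanes $R^\perp$, $R\in\mathcal R$, at distinct points. Run the $L$-MMP with scaling along this segment. After the flip of $R$ the ray $-R$ is effective, so the next step occurs at a later point of the segment. We therefore reach a final model after at most $\#\mathcal R$ flips. A flip is determined by its output and its ray, so each model has at most $\#\mathcal R$ predecessors.

\step{3} If $L$ is nef on $Y'$, then it is semi-ample with Moishezon contraction. It vanishes on no curve, so it is K\"ahler. There is at most one such model.

Now fix $R\in\mathcal R$ and consider the contractions $\pi':Y'\to T'$ of $R$ of a fixed type, divisorial or of fiber type. We claim that the targets are small models of one of them, say $T_0$. In the divisorial case, the exceptional divisor is the only prime divisor which is negative on $R$, so it does not depend on $Y'$. In the other case, the nef b-class given by a K\"ahler class of one target has its trace in $R^\perp$. It is therefore trivial on the general fibers of all the contractions, so the fibrations agree bimeromorphically. The prime divisors of $T'$ correspond bijectively to the vertical prime divisors of $Y'$, since these are pullbacks by (D3). This proves the claim. Moreover $T'$ determines $Y'$, because $-L$ is K\"ahler over $T'$.

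Choose a K\"ahler class $\kappa_0$ on $T_0$ such that $\kappa-\kappa_0$ is big. Let $P$ be a divisor over $T'$ and $t=\tau_P((\kappa_0)_{T'})$. By \eqref{eq: dagger}, $t\mult_E\pi'^*P\le A_{Y'}(E)$ for all $E$. Since $\kappa\cdot R\ge0$, the class $-K_{Y'}$ is ample over $T'$. Apply Theorem \ref{thm: hp} with zero boundary and with nef part a K\"ahler class $\equiv_{T'}-K_{Y'}$. We get $t\le t_P\le A_{T'}(P)$, where the last inequality follows from the negativity lemma. So $T'\in\Mm(T_0,\kappa_0)$, which is finite by induction.
\end{proof}

\begin{cor}\label{cor: klt}
Every MMP for a $\Qq$-factorial klt pair with big nef part terminates.
\end{cor}
\begin{proof}
We may assume that all steps $Y_i\dashrightarrow Y_{i+1}$ are flips and, by (M1), that the pair on $Y_1$ is polarized by $\omega$. Let $W$ be a log resolution of this pair. Its log discrepancies are at least $\delta A_W(E)$ for some $\delta>0$. Positive currents in $\omega$ have bounded Lelong numbers on $W$, so Skoda's theorem gives $\tau_E(\omega)\le cA_W(E)$ for some $c$. Log discrepancies do not decrease along the MMP. By \eqref{eq: member}, all $Y_i$ lie in $\Mm(Y_1,\epsilon\omega)$, where $\epsilon=\min\{1,\delta/c\}$. They are pairwise distinct, so there are finitely many.
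\end{proof}

\section{Special termination}\label{sec: special}

In any MMP for a $\Qq$-factorial dlt pair, all but finitely many steps are flips whose flipping loci contain no stratum. The next lemma replaces the coefficient estimate in \cite[Lemma 6.1]{HL26}.

\begin{lem}\label{lem: difficulty}
Let $(Y_i,B_i,\bb)$, $i\ge1$, be a sequence of such flips, with classes $L_i$. Let $S_i\subset Y_i$ be the transforms of a stratum, and assume that all flips are isomorphisms near the strata properly contained in $S_i$. Let $\rho:Y_1\dashrightarrow X$ be a meromorphic map to a variety, $\omega$ a K\"ahler class on $X$, and $\ee=\rho^*\overline\omega$. Assume one of the following.
\begin{enumerate}
\item[(a)] $\bb-\ee$ is nef, and $L_i$ is the trace of $\rho^*\overline\xi$ for a fixed $\xi\in H^{1,1}(X)$.
\item[(b)] There is a divisor $C\ge0$, with transforms $C_i$, such that the pairs $(Y_i,B_i+C_i,\bb+\ee)$ are lc and crepant to one another.
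\end{enumerate}
Then for $i\gg0$ the flipped locus in $Y_i$ contains no divisor of $S_i$.
\end{lem}
\begin{proof}
Let $a_i(P)$ be the log discrepancy of a divisor $P$ over $S_i$. It is non-decreasing in $i$. If $P$ is a divisor of $S_i$ in the flipped locus, then $a_1(P)\le a_{i-1}(P)<a_i(P)\le1$, and the center of $P$ on $S_1$ meets the klt locus. There are finitely many $P$ with these properties. Fix one. It suffices to show that $a_i(P)$ takes finitely many values on the set of $i$ for which $P$ is a divisor of $S_i$.

For such an $i$, let $m$ be as in Lemma \ref{lem: cover}. Then $0<a_1(P)\le a_i(P)\le1/m$, so $m$ is bounded. Let $q:W\to Y_i$ be a resolution on which $\rho$ is a morphism. For $\zeta\in H^{1,1}(X)$ write
\[
q^*\zeta_{Y_i}=\rho^*\zeta+G(\zeta),
\]
where $G(\zeta)$ is $q$-exceptional. The divisor $G(\omega)$ is effective, and its support is the preimage of the indeterminacy locus of $\rho$ on $Y_i$. Under either hypothesis it contains no lc place. So we may take $q$ to be an isomorphism over the general point of $S_i$. Let $S_W$ be the transform of $S_i$ and put $\ell_i(\zeta)=\mult_P(G(\zeta)|_{S_W})$.

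We claim that there is an effective $1$-cycle $\Gamma$ on $X$ such that
\begin{equation}\label{eq: cycle}
m\,\ell_i(\zeta)=\zeta\cdot\Gamma\quad\text{for all }\zeta.
\end{equation}
In the cover of Lemma \ref{lem: cover}, take a disc $\delta\subset\widetilde S$ transversal to the preimage of $P$ at a general point $o$. The set over which $q$ is not an isomorphism has codimension at least two. So a general smooth surface germ in $\widetilde Y$ containing $\delta$ meets its preimage at most in $o$. Resolve the map from this surface to $W$ by blowing up points over $o$, and let $\delta'+\Gamma'$ be the total transform of $\delta$. The pullback of $G(\zeta)$ is exceptional over the surface, so its intersection with $\delta'+\Gamma'$ is zero. Its intersection with $\delta'$ is $m\ell_i(\zeta)$, and its intersection with $\Gamma'$ is $-\rho^*\zeta\cdot\Gamma'$. Thus the pushforward $\Gamma$ of $\Gamma'$ satisfies \eqref{eq: cycle}.

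In case (a), adjunction for $(Y_i,B_i,\bb-\ee)$ gives $a_i(P)+\ell_i(\omega)\le1$. Also $a_i(P)+\ell_i(\xi)$ is independent of $i$. In case (b),
\[
a_i(P)=a_0+\ell_i(\omega)+\mult_P(C_i|_{S_i}),
\]
where $a_0\ge0$ is independent of $i$. The last term is at most $1$, so it lies in a finite set by Lemma \ref{lem: cover}.

In both cases $\ell_i(\omega)\le1$. Hence $\Gamma$ has bounded degree, and there are finitely many possibilities for its class. So there are finitely many possibilities for $\ell_i$, and therefore for $a_i(P)$.
\end{proof}

\begin{lem}\label{lem: linear}
Let $(Y,B,\bb)$ and $f$ satisfy the conclusion of Theorem \ref{thm: cy}, with $L_T$ K\"ahler. Let $H$ be a nef class on $Y$. Then there is $\epsilon_0>0$ such that, for every divisor $E$ over $Y$, the function $\epsilon\mapsto\sigma_E(L+\epsilon H)$ is affine on $(0,\epsilon_0]$.
\end{lem}
\begin{proof}
Take $W$ in \eqref{eq: dec} to be a log resolution. By Lemma \ref{lem: contract}, an MMP for $(W,B_W^{\ge0},\bb)$ over $T$ leads to a model $W'$ on which the class of the pair is $L_T$. For small $\epsilon_1>0$, this remains an MMP after $\epsilon\overline H$ is added to the nef part, for all $\epsilon\le\epsilon_1$. Passing to $W'$ changes our function by an affine one.

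The class $M=L_T+\epsilon_1H_{W'}$ is pseudo-effective and is the class of an lc pair on $W'$. Put $c=\epsilon_1/\epsilon-1$, so that
\[
L_T+\epsilon H_{W'}=\tfrac{\epsilon}{\epsilon_1}(M+cL_T).
\]
Choose $c_0$ so that (M3) applies to $c_0L_T$. For a K\"ahler class $A$ on $W'$, an $(M+c_0L_T+A)$-MMP is over $T$ and ends with a nef model. The same program works for all $c\ge c_0$. So $\sigma_E(M+cL_T+A)$ is independent of $c\ge c_0$. Let $A\to0$.
\end{proof}

\section{Gluing theory}\label{sec: glue}

\subsection{Vertical strata}

The following is a variant of the connectedness principle; compare \cite[Section 4.4]{Kol13} and \cite{FS23,Bir24}. Step 2 uses the intersection-theoretic proof of Izumi's inequality, as in \cite{BFJ14}.

\begin{lem}\label{lem: connected}
Let $S$ be a stratum of a $\Qq$-factorial dlt pair with class $L$. Let $g:S\to V$ be a contraction of varieties such that $L|_S$ comes from $V$, and let $\partial S$ be the union of the vertical strata in $S$.
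\begin{enumerate}
\item The fibers of $\partial S\to g(\partial S)$ are connected.
\item Let $S'\subset S$ be a horizontal stratum with Stein factorization $S'\to V'\to V$. Then the image of $\partial S'$ in $V'$ is the whole preimage of $g(\partial S)$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $d=\dim S\ge2$. Fix $v\in g(\partial S)$.

\step{1} Take a log resolution of $S$ which is an isomorphism over the general points of the horizontal strata, and on which the preimage of $g(\partial S)$ is part of the simple normal crossing divisor. Let $(U,\Theta,\bb)$ be the associated dlt model, and write $\lfloor\Theta\rfloor=G+G'$ with $G$ vertical and $G'$ horizontal. Every vertical stratum of $U$ lies in $G$, because this holds on the resolution. So $G$ maps onto $\partial S$, and all strata of $(U,\Theta-G,\bb)$ are horizontal.

The class of this last pair is $\equiv_V-G$. Run its MMP over $V$ with scaling of a K\"ahler class $H$. All contracted curves meet $G$, so the exceptional loci are vertical. For any $\lambda>0$ we reach a model $U_i$ on which $-G_i+\lambda H_i$ is nef over $V$, by steps which are negative for this class. All the pairs $(U_j,\Theta_j,\bb)$ are crepant to one another.

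\step{2} \emph{If $\lambda$ is small, then $G_i$ contains the fiber of $U_i$ over $v$.}

Fix a resolution $W\to U$ on which the fiber over $v$ is a simple normal crossing divisor $\sum F_k$, one of whose components maps into $G$. Fix a K\"ahler class $\kappa$ on $W$. On a common resolution of $W$ and $U_i$, the pullback of $-G_i+\lambda H_i$ is $\lambda H-\Gamma'$, where the divisor $\Gamma'$ lies between the pullbacks of $G$ and $G_i$. Let $\Gamma$ be its image on $W$, and put $c_k=\mult_{F_k}\Gamma$.

The class $\lambda H-\Gamma$ is the pushforward of a class which is nef over $V$. So it is pseudo-effective on $F_k$, and $(\lambda H-\Gamma)\cdot F_k\cdot\kappa^{d-2}\ge0$. Hence
\[
c_l\le c\,(c_k+\lambda)\quad\text{whenever }F_k\cap F_l\ne\emptyset,
\]
with $c$ independent of $\lambda$. One $c_l$ has a positive lower bound, and the fiber is connected. So all $c_k$ are positive when $\lambda$ is small. By the negativity lemma, $\Gamma'$ is at least the pullback of $\Gamma$. The claim follows.

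\step{3} We prove (1). Let $U_j\to\overline U\leftarrow U_{j+1}$ be a step. Since $G_j$ is positive on the contracted ray, $G_j$ and $G_{j+1}$ have the same image in $\overline U$. By Step 2 and descending induction on $j$, it suffices to show that $G_j$ has connected fibers over $\overline U$.

By Chow's lemma, some blow-up of $\overline U$ with vertical center dominates $U_j$. On its normalization we can write $G_j'\equiv_{\overline U}\nu+F$, where $\nu$ is K\"ahler and $F\ge0$ is vertical. On a log resolution, add $\epsilon(F-G_j')$ to the crepant boundary of $(U_j,\Theta_j,\bb)$ and add $\epsilon\nu$ to its nef part. For small $\epsilon$ this defines a pair on $U_j$ whose class comes from $\overline U$. Its non-klt locus is exactly $G_j$, because every lc center of $(U_j,\Theta_j,\bb)$ not contained in $G_j$ is horizontal and lies in $G_j'$. Now apply Lemma \ref{lem: vanishing}.

\step{4} We prove (2). Let $S_i'\subset U_i$ be the transform of $S'$. Adjunction from $(U_i,\Theta_i,\bb)$ gives a pair on $S_i'$ which is crepant to the one on $S'$. By Lemma \ref{lem: cover} for $(U_i,\Theta_i-G_i,\bb)$, each component of $G_i\cap S_i'$ has coefficient at least $(1-\frac1m)+\frac1m=1$. So it is a vertical lc place, and its center on $S'$ lies in $\partial S'$. By Step 2, the images of these components contain every point of $V'$ over $v$.
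\end{proof}

\subsection{Gluing along the boundary}

\begin{prop}\label{prop: glue}
Let $(Y,B,\bb)$ be a $\Qq$-factorial dlt pair whose class $L$ is semi-ample on every stratum. Let $f:Y\to X$ be a bimeromorphic morphism and $\omega$ a K\"ahler class on $X$ such that $\bb-\overline\omega$ is nef. Assume one of the following.
\begin{enumerate}
\item[(a)] $L$ comes from $X$.
\item[(b)] $L-f^*\omega$ is nef, and $L$ has a potential near each fiber of $f$ over a Zariski open set $X^0$ which meets the image of every stratum.
\end{enumerate}
Then $L$ is semi-ample on $\Sigma=\lfloor B\rfloor$.
\end{prop}
\begin{proof}
Fix a form $\theta$ representing $L$, pulled back from $X$ in case (a). A function on an open subset of a union of strata is called holomorphic, or a potential, if it is so on each stratum. For a finite surjection of normal spaces, $\tr$ denotes the average over the fibers, counted with multiplicities. It preserves holomorphic and pluriharmonic functions.

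\step{1} \emph{One stratum.} Let $g_S:S\to T_S$ be the contraction of $L|_S$, and let $S\to V_S$ be the Stein factorization of $(f,g_S)$. In case (a), $V_S$ is finite over $X$. In case (b), $V_S=T_S$, and it is finite over $X^0$. So the union $\partial S$ of the strata which are vertical over $V_S$ consists of the strata $S'\subset S$ with $f(S')\ne f(S)$. Put $\partial T_S=g_S(\partial S)$. We claim:
\begin{itemize}
\item[(G1)] For $t\in\partial T_S$ the set $\partial S\cap g_S^{-1}(t)$ is connected. Every holomorphic function near it on $\partial S$ comes from a holomorphic germ on $(T_S,t)$.
\item[(G2)] If $S'\subset S$ and $f(S')=f(S)$, then $T_{S'}\to T_S$ is finite and surjective, and $\partial T_{S'}$ is the preimage of $\partial T_S$.
\end{itemize}
By Lemma \ref{lem: cbf}, $V_S$ carries an lc pair with class $L$ and big nef part, whose non-klt locus is the image of $\partial S$. By Lemma \ref{lem: connected}(1), a function as in (G1) descends to this weakly normal locus. So (G1) follows from Lemma \ref{lem: vanishing} for $V_S\to T_S$.

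In (G2), the map $V_{S'}\to V_S$ is finite and surjective, hence open. The fibers of $V_{S'}\to T_{S'}$ are the connected components of the preimages of the fibers of $V_S\to T_S$. By openness, each of them maps onto such a fiber. So (G2) follows from Lemma \ref{lem: connected}(2).

\step{2} \emph{The strata with a given image $V\subset X$.} Let $\mathcal T$ be the disjoint union of the $T_S$ with $f(S)=V$. The maps in (G2) generate an equivalence relation on $\mathcal T$.

The classes of general points have bounded size. In case (b) this holds because $\mathcal T\to V$ is generically finite. In case (a), attach to $t\in T_S$ the image $F_t$, in the normalization $V^\nu$, of the fiber of $V_S\to T_S$ over $t$. Equivalent points have the same $F_t$, by the proof of (G2). The preimage of $F_t$ in $V_S$ is null, and the fiber over $t$ is one of its connected components. By openness, the number of these components is at most the degree of $V_S\to V^\nu$.

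The relation is a union of compositions of finite correspondences. By openness again, each irreducible component of such a composition dominates a component of $\mathcal T$ on either side. By the bound just proved, only finitely many components occur. So the relation is analytic. As $\mathcal T$ is normal, sending a general point to its class extends to a morphism to a symmetric product. Let $T$ be the normalization of the image. Then $\mathcal T\to T$ is finite, and its fibers are the equivalence classes.

Let $\partial T\subset T$ be the image of the sets $\partial T_S$. By (G2), its preimage in $T_S$ is $\partial T_S$. By (G1) and $\tr$, for $t\in\partial T$ we obtain:
\begin{itemize}
\item[(G3)] The union of the fibers of the $\partial S$ over $t$ is connected. Every holomorphic function near it comes from a holomorphic germ on $(T,t)$.
\end{itemize}

\step{3} \emph{Over a neighborhood of any $t\in T$, the strata $S$ with $f(S)=V$ carry potentials $\phi_S$ such that $\phi_S|_{S'}=\phi_{S'}$ whenever $S'\subset S$.}

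In case (a), choose one $S$ and a point of $T_S$ over $t$. The preimage of $F_t$ in $V_S$ lies in finitely many fibers over $T_S$, so $\theta$ has a potential near it. Its trace is a potential near $F_t$ on $V^\nu$. Pull this back to all the strata.

In case (b), start with arbitrary potentials $\phi_S$ over a neighborhood of $t$. Let $t'$ be a nearby point over $X^0$, and $\psi$ a potential near the corresponding fiber of $f$. The differences $\phi_S-\psi$ descend to a pluriharmonic function $u$ on $\mathcal T$ near the fiber over $t'$. The function $w=u-\tr u$ does not depend on $\psi$. So it is defined near the fiber over $t$, outside a nowhere dense analytic subset.

The values of $u$ at two equivalent points differ by a sum of boundedly many values of the functions $\pm(\phi_S-\phi_{S'})$. Hence $w$ is locally bounded. It extends pluriharmonically on a resolution, and so on $\mathcal T$ by (D1). The potentials $\phi_S-w$ equal $\psi+\tr u$ over $X^0$, so they are compatible everywhere.

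\step{4} List the images of the strata as $V_1,V_2,\dots$ in order of non-decreasing dimension. Let $\Sigma_k$ be the union of the strata with image among $V_1,\dots,V_k$. We construct inductively a reduced compact space $Q_k$ and a surjection $g_k:\Sigma_k\to Q_k$ such that
\begin{itemize}
\item on each stratum $S$, the map $g_k$ is $g_S$ followed by a finite morphism;
\item $\theta$ has a potential near each fiber of $g_k$.
\end{itemize}
Start with $Q_0=\emptyset$. Given $g_{k-1}$, let $T$ be the space of Step 2 for $V=V_k$. If $f(S)=V_k$, then $S\cap\Sigma_{k-1}=\partial S$. The map $g_{k-1}$ contracts exactly the null subspaces, so by (G3) it induces a finite morphism $\partial T\to Q_{k-1}$.

The pushout of a closed embedding along a finite morphism exists in the category of complex spaces \cite{Kau70}. Put $Q_k=Q_{k-1}\sqcup_{\partial T}T$. The maps on the strata agree on their intersections and define $g_k$.

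Near a fiber over $Q_k\setminus Q_{k-1}$, Step 3 gives a potential. Near a fiber over $x\in Q_{k-1}$, take a potential $\phi$ on $\Sigma_{k-1}$. For each of the finitely many $t\in\partial T$ over $x$, take the potentials $\phi_S$ of Step 3. The differences $\phi-\phi_S$ are pluriharmonic on the strata of $\partial S$. Normalize their conjugates to vanish over $t$. By (G3), the differences are then the real part of a single holomorphic germ on $(T,t)$. After adding this real part to the $\phi_S$, all the potentials agree. This completes the induction.

Finally, $\Sigma$ is weakly normal. So the last $g_k$ is a morphism, and the potentials are potentials on the complex space $\Sigma$. Let $\Sigma\to Q$ be the Stein factorization. By (D1), $L|_\Sigma$ descends to $Q$. The descended class becomes K\"ahler on the finite cover $\bigsqcup T_S\to Q$, so it is K\"ahler by Lemma \ref{lem: kahler}(2).
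\end{proof}

\subsection{Extension from the boundary}

We use Fujiki's theorem \cite[Theorem 2]{Fjk75}. Let $A$ be an effective Cartier divisor on a complex space $T$, and $g:A\to A'$ a proper surjection. Assume that $\Oo_A(-A)$ is $g$-ample and that $R^1g_*\Oo_A(-kA)=0$ for all $k>0$. Then there is a proper morphism $T\to Z$ which restricts to $g$ on $A$ and is an isomorphism from $T\setminus A$ onto $Z\setminus A'$.

\begin{prop}\label{prop: extend}
Let $(Y,B,\bb)$ be a $\Qq$-factorial dlt pair with big nef part and nef class $L$. If $L$ is semi-ample on $\Sigma=\lfloor B\rfloor$, then $L$ is semi-ample.
\end{prop}
\begin{proof}
\textbf{Step 1.} Run an MMP for the klt pair $(Y,B-\Sigma,\bb)$, using only $L$-trivial rays. By Corollary \ref{cor: klt} it stops at a model $Y'$. The pair $(Y',B',\bb)$ is crepant to $(Y,B,\bb)$, and its non-klt locus is the transform $\Sigma'$ of $\Sigma$. Let $W$ be a common log resolution and $W_1=B_W^{=1}$. Then $L|_{W_1}$ is semi-ample.

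Suppose that we end with a Mori fiber space $Y'\to T$. Then $L$ descends to $T$, and $\Sigma'$ dominates $T$. By Lemma \ref{lem: vanishing}, $W_1\to T$ is a contraction. So $L$ is semi-ample by (D2).

Otherwise $L$ is positive on each of the finitely many $(L-\Sigma')$-negative extremal rays. Then $L-\epsilon\Sigma'$ is nef for all small $\epsilon>0$, and semi-ample by Theorem \ref{thm: hx}(2). These classes have the same null subspaces, hence the same contraction $Y'\to T$. So $L$ descends to a class $L_T$. By (D3), a multiple of $\Sigma'$ is the pullback of an effective Cartier divisor $A$ on $T$. The class $L_T-\epsilon A$ is K\"ahler for small $\epsilon>0$, so we may assume $A\ne0$.

Let $q:W\to T$ be the induced map. By Lemma \ref{lem: vanishing}, $W_1\to A_{\rm red}$ is a contraction. Thus $L_T$ is semi-ample on $A_{\rm red}$. Let $g:A_{\rm red}\to Q$ be its contraction. Then $-A$ is $g$-ample.

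\step{2} Fix a small $\delta>0$. Use \eqref{eq: kodaira}, with $F$ small, and put
\[
\Theta_t=B_W+F+tq^*A,\qquad I_t=q_*\Oo_W(-\lfloor\Theta_t\rfloor).
\]
Then $I_0$ is the ideal of $A_{\rm red}$. Since $(Y',B'-\epsilon\Sigma',\bb)$ is klt, $I_{k-\delta}=\Oo_T(-kA)$ for all integers $k$. Choosing $F$ generally, we may assume that $\lfloor\Theta_t\rfloor$ jumps by one prime divisor at a time.

Suppose that it jumps by $E$ at $t>0$, and let $\mathcal E=\Oo_E(E-\lfloor\Theta_t\rfloor)$. By Kawamata--Viehweg vanishing over $T$, the corresponding quotient of consecutive ideals is $q_*\mathcal E$. The class of $\mathcal E$ is
\[
K_E+\{\Theta_t\}|_E+(\kappa-L_T-tA)|_E,
\]
and the last term is K\"ahler over both $T$ and $Q$. Vanishing for $E\to T$ and $E\to Q$ gives $R^ig_*(q_*\mathcal E)=0$ for $i>0$. Regard $g$ as a continuous map. It follows that
\begin{equation}\label{eq: acyclic}
R^ig_*(I_s/I_t)=0\quad\text{for }i>0\text{ and }0\le s\le t.
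\end{equation}

\step{3} By \eqref{eq: acyclic}, $g_*\Oo_A\to\Oo_Q$ is surjective. So a local embedding of $Q$ lifts to a proper holomorphic map from an open subset of $A$ to an open subset of some $\mathbb C^N$. Its Stein factorization shows that $(Q,g_*\Oo_A)$ is a complex space, and $g$ extends to a morphism from $A$ to this space. By \eqref{eq: acyclic} again, Fujiki's theorem applies. After Stein factorization we obtain a contraction $h:T\to Z$ which is an isomorphism off $A$ and whose fibers in $A$ are those of $g$.

The divisor $-A$ is $h$-ample, so $R^1h_*I_{k-\delta}=0$ for $k\gg0$. By \eqref{eq: acyclic}, $R^1h_*I_0=0$. In particular, $Q$ is embedded in $Z$. Along $A$, taking real parts gives an exact sequence
\[
0\to I_0\to\Hh_T\to\Hh_{A_{\rm red}}\to0.
\]
So $R^1h_*\Hh_T\to R^1g_*\Hh_{A_{\rm red}}$ is injective along $Q$. By (D1), $L_T$ descends to a class $L_Z$, which is K\"ahler on $Q$. A K\"ahler form in $L_T-\epsilon A$ plus the current $\epsilon[A]$ gives a function $\varphi$ as in Lemma \ref{lem: kahler}(1). Thus $L_Z$ is K\"ahler, and $L$ is semi-ample by (D2).
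\end{proof}

\section{Proof of Theorems \ref{thm: cy} and \ref{thm: bpf}}\label{sec: proof}

\begin{proof}[Proof of Theorem \ref{thm: bpf}]
We use induction on $\dim X$. Add $\overline\omega$ to the nef part and take a dlt model $Y\to X$, with class $L$. For a stratum $S$, let $S\to V_S\to X$ be the Stein factorization. By Lemma \ref{lem: cbf}, $V_S$ carries a polarized lc pair with class $L$. So $L|_S$ is semi-ample by induction. By Propositions \ref{prop: glue}(a) and \ref{prop: extend}, $L$ is semi-ample on $Y$, and so on $X$ by (D2). Its contraction is Moishezon by Lemma \ref{lem: vanishing}.
\end{proof}

In the setting of Theorem \ref{thm: cy}, let $f^*\gamma$ be the class of $(Y,B+C,\bb+\ee)$. On a high resolution, let $\Phi$ be the difference of the crepant boundaries of the two pairs. Then
\begin{equation}\label{eq: phi}
L=\gamma-\ee_W-\Phi.
\end{equation}
The divisor $\Phi$ has trace $C$ on $Y$, and it is effective by the negativity lemma. It contains no lc place of $(Y,B,\bb)$.

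\subsection{The bimeromorphic case}

\begin{prop}\label{prop: bir}
Assume Theorem \ref{thm: cy} in dimension $<n$. In its setting, let $\dim Y=n$, let $f$ be bimeromorphic, and let $(Y,B,\bb)$ be $\Qq$-factorial and dlt. Then an $L$-MMP over $Z$ with scaling of a K\"ahler class terminates. On the last model, $L+\omega_Z$ is semi-ample for some K\"ahler class $\omega_Z$ on $Z$.
\end{prop}
\begin{proof}
We may add K\"ahler classes of $Z$ to $\bb$ whenever convenient. In particular we may assume that $\bb$ is big. The hypotheses persist along the MMP, and the pairs $(Y_i,B_i+C_i,\bb+\ee)$ are crepant to one another. By adjunction, Theorem \ref{thm: cy} applies to the Stein factorization of $S\to Z$ for every stratum $S$ on which $L$ is pseudo-effective.

\step{1} Suppose that the MMP is infinite. Its scaling numbers $\lambda_i$ tend to $0$. If the flips eventually avoid $\lfloor B_i\rfloor$, they form an MMP for the klt pair with boundary $B_i-\lfloor B_i\rfloor$. This contradicts Corollary \ref{cor: klt}. So there is a minimal stratum $S$ which meets infinitely many flipping loci. By Lemma \ref{lem: difficulty}(b), after discarding finitely many steps, no flipped locus contains a divisor of $S_i$.

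Let $H$ be the nef class on $Y_1$ at the first scaling number. Then $L+\epsilon H$ is nef on $Y_i$ for $\epsilon$ in an interval $J_i$. These intervals tend to $0$, and infinitely many of them have positive length. On a common resolution of $S_1$ and $S_i$ we have, for $\epsilon\in J_i$,
\[
(L+\epsilon H)|_{S_1}=(L+\epsilon H)|_{S_i}+N_i+\epsilon N_i',
\]
where $N_i+\epsilon N_i'$ is effective and exceptional over $S_i$. So $L|_{S_1}$ is pseudo-effective, and
\[
\sigma_E\big((L+\epsilon H)|_{S_1}\big)=\mult_E(N_i+\epsilon N_i')\quad\text{for }\epsilon\in J_i.
\]
By induction and Lemma \ref{lem: linear}, the left side is affine for small $\epsilon$, on an interval independent of $E$. Hence $N_i$ is the same for infinitely many $i$. But $N_i$ is non-decreasing, and it increases at every flip which meets $S$. This is a contradiction.

\step{2} We may now assume that $L-\omega_Z$ and $\bb-\overline{\omega_Z}$ are nef. On each stratum, induction gives a decomposition \eqref{eq: dec}, and $N=0$ by Lemma \ref{lem: zariski}. After enlarging $\omega_Z$, the class $L$ is semi-ample on all strata.

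By \eqref{eq: phi}, $-\Phi$ is nef over $Z$. So $\Supp\Phi$ is the preimage of an analytic subset $Z\setminus Z^0$, which contains the image of no stratum. Over $Z^0$, both $\ee_W$ and $-\ee_W$ are nef on the fibers. So the map which defines $\ee$ factors through $Z^0$, and $L$ has a potential near each fiber over $Z^0$. Now Propositions \ref{prop: glue}(b) and \ref{prop: extend} show that $L$ is semi-ample.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm: cy}]
We use induction on $\dim Y$.

\step{1} Assume that $f$ is bimeromorphic. Apply Proposition \ref{prop: bir} to a dlt model, with $C$ replaced by the trace of $\Phi$. Let $T$ be the target of the contraction of $L+2\omega_Z$ on the last model. Then $T$ maps to $Z$, and \eqref{eq: dec} holds with $N\ge0$ exceptional over $T$.

Every prime divisor $P$ of $T$ is a divisor of $Y$. Otherwise, a general curve in $P\subset W$ which is contracted over $Y$ would have positive degree on $L_T$, whereas $L_T\equiv_Y-N$. This proves the theorem in this case. The same argument with $L_T=\gamma-\ee_W-\Phi-N$ shows:
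\begin{equation}\label{eq: small}
\text{every prime divisor of $T$ which is exceptional over $Z$ is a component of $C$.}
\end{equation}

\step{2} Assume that $\dim Z<\dim Y$. Restrict \eqref{eq: phi} to a very general fiber. Since $L$ is pseudo-effective there, $\Phi$ is vertical and the map defining $\ee$ contracts the general fibers. So $\ee$ is the pullback of a semi-ample b-class on $Z$, also denoted by $\ee$. By Lemma \ref{lem: cbf}, the pair $(Y,B+C,\bb+\ee)$ induces an lc pair $(Z,\Delta_Z,\bb'+\ee)$ with class $\gamma$, where $\bb'$ is nef.

For a divisor $P$ over $Z$, put
\[
c_P=\max_Q\frac{\mult_QC}{\mult_Qf^*P},
\]
where $Q$ runs through the components of $C$ which dominate $P$. Put $c_P=0$ if there are none. If $Q$ attains the maximum, then $t_P\le(1-\mult_QC)/\mult_Qf^*P\le1-c_P$.

So there is a dlt model $(Z',\Delta',\bb'+\ee)$ containing the finitely many $P$ with $c_P>0$, and $C'=\sum c_PP\le\Delta'$. Apply Step 1 to $(Z',\Delta'-C',\bb')\to Z$. We obtain $T\to Z$ and $L_T$. On a resolution of $T$ we have $L_T=\gamma-\ee-\Psi$ for an effective divisor $\Psi$. Moreover $\mult_P\Psi\ge c_P$ for all $P$, with equality if $P$ is a divisor of $T$.

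On a high resolution $W$ of $Y$, put $N=g^*\Psi-\Phi$. Then \eqref{eq: dec} holds. By the definition of $c_P$, the trace of $N$ on $Y$ is effective. Since $-N$ is nef over $Y$, we have $N\ge0$.

Let $P$ be a prime divisor of $T$. If $c_P>0$, then a divisor $Q$ which attains the maximum is not a component of $N$. If $c_P=0$, then $P$ is a divisor of $Z$ by \eqref{eq: small}, and no divisor of $Y$ which dominates it is a component of $N$. This completes the proof.
\end{proof}

\section{Existence and termination of the minimal model program}\label{sec: main}

\subsection{Existence}

\begin{proof}[Proof of Theorem \ref{thm: flip}]
Choose a K\"ahler class $\omega\equiv_Z-(K_X+B+\bb_X)$. Apply Theorem \ref{thm: cy} with $C=0$ and $\ee=\overline\omega$, and put $X^+=T$. By \eqref{eq: small}, $X^+\to Z$ is small. We have $K_W+B_W-N+\bb_W=g^*L_T$, where $N\ge0$ is exceptional over $X^+$. So $(X^+,B^+,\bb)$ is an lc pair with class $L_T$, which is K\"ahler over $Z$.
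\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: mmp}]
(1) The rational curves $C$ with $0<-D\cdot C\le2n$ and $(D+\omega)\cdot C<0$ have bounded degree. Let $C_1,\dots,C_s$ represent their classes. Suppose that $D+\omega+\omega'$ is not nef for some K\"ahler class $\omega'$. Its pullback to a dlt model is negative on an extremal ray. By Theorem \ref{thm: hx}(1) and perturbation, this ray contains a rational curve on which $-D$ has degree at most $2n$. Taking its image, we see that $D+\omega+\omega'$ is negative on some $C_j$.

The right side of the asserted equality is a closed subcone of $\NA(X)$. If it were smaller, some non-nef class $\xi$ would be positive on all its nonzero elements. By convex separation, $\xi-a(D+\omega)$ would be K\"ahler for some $a>0$. Then $\xi$ would be negative on some $C_j$, a contradiction.

(2) By (1), the supporting classes of $R$ form a non-empty open subset of $R^\perp$. A large multiple of each has the form $D+\omega$ with $\omega$ K\"ahler. By Theorem \ref{thm: bpf} these classes are semi-ample. They have the same null subspaces, hence the same contraction $f$. All assertions follow.

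(3) This follows from (1), (2) and Theorem \ref{thm: flip}.
\end{proof}

\subsection{Termination}

\begin{lem}\label{lem: repolarize}
Let $(X,B,\bb)$ be a polarized lc pair with class $D$. Consider a $D$-step, with $E$ as in Definition \ref{defn: step}. For small $\epsilon>0$, the divisor $B_W-(1-\epsilon)E$ and the class $\bb_W-\epsilon E$ define a polarized lc pair on $X^+$ with class $D^+$.
\end{lem}
\begin{proof}
Choose a K\"ahler class $\omega_Z$ such that $\omega^+=D^++\omega_Z$ is K\"ahler. If $\omega$ polarizes the given pair, then
\[
\bb_W-\epsilon E=(\bb_W-\omega)+\big(\omega-\epsilon(D+\omega_Z)\big)+\epsilon\omega^+,
\]
and the first two terms are nef for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: term}]
We prove, by induction on the dimension, that the class $D$ of a polarized lc pair $(X_1,B,\bb)$ admits no infinite sequence of steps $X_i\to Z_i\leftarrow X_{i+1}$ in the sense of Definition \ref{defn: step}. Suppose that there is such a sequence, with classes $D_i$ and divisors $E_i$.

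\step{1} Take a dlt model $Y_1\to X_1$. Given a crepant $\Qq$-factorial dlt pair $Y_i\to X_i$, apply Proposition \ref{prop: bir} over $Z_i$, with $C$ and $\ee$ as in the proof of Theorem \ref{thm: flip}. We obtain a non-empty finite MMP $Y_i\dashrightarrow Y_{i+1}$, which is an isomorphism over the complement of the center of the step. The contraction of its last class is the unique small model over $Z_i$ on which $D$ is relatively K\"ahler. So it is a crepant morphism $Y_{i+1}\to X_{i+1}$.

Together these programs form an infinite MMP. From some point on it consists of flips which preserve all strata. Then no stratum maps into the center of a step. By Corollary \ref{cor: klt}, some stratum has an image which meets infinitely many centers. Let $S$ be minimal with this property, with transforms $S_i\subset Y_i$. Apply Lemma \ref{lem: difficulty}(a), with $\rho$ the map to $X_1$. There is $k$ such that, from $Y_k$ on, no flipped locus contains a divisor of the transform of $S$. Hence the restriction of $E_i$ to the transform of $S$ is exceptional over $S_{i+1}$ for $i\ge k$.

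\step{2} Let $V_i$ and $\overline V_i$ be the Stein factorizations of $S_i\to X_i$ and $S_i\to Z_i$. We have bimeromorphic morphisms $V_i\to\overline V_i\leftarrow V_{i+1}$, and $-D_i$ and $D_{i+1}$ are K\"ahler over $\overline V_i$. By (D4), the restriction of $E_i$ descends to a divisor of class $D_i-D_{i+1}$ on a common resolution of $V_i$ and $V_{i+1}$.

For $i\ge k$ this divisor is exceptional over $V_{i+1}$, because every prime divisor of $V_{i+1}$ is dominated by one of $S_{i+1}$. It is nonzero for infinitely many $i$. When it is zero, both morphisms are isomorphisms. So $D_k|_{V_k}$ admits an infinite sequence of steps.

\step{3} Apply Lemma \ref{lem: repolarize} to the first $k-1$ steps. We get a polarized lc pair on $X_k$ with class $D_k$ and nef part $\bb'=\bb-\sum_{j<k}\epsilon_jE_j$, where $0<\epsilon_j<1$. It has the same lc places as the original pair on $X_k$. Each $E_j$ is exceptional over $Y_k$ and vanishes over the general points of the strata. So replacing $\bb$ by $\bb'$ on $Y_k$ gives a dlt pair with the same boundary and the same strata. By adjunction and Lemma \ref{lem: cbf}, $D_k|_{V_k}$ is the class of a polarized lc pair. Since $\dim V_k<\dim X_1$, Step 2 contradicts the induction hypothesis.

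Thus every $D$-MMP ends with a nef class or with a Mori fiber space. Steps preserve pseudo-effectivity in both directions, so the first case occurs exactly when $D$ is pseudo-effective. In that case the last class is semi-ample by Lemma \ref{lem: repolarize} and Theorem \ref{thm: bpf}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: mfs}]
Let $D=K_X+B+\bb_X$ and let $\omega$ be a K\"ahler class. Choose $\epsilon>0$ such that $D+\epsilon\omega$ is not pseudo-effective. We run the $(D+\epsilon\omega)$-MMP with scaling of $\omega$. By Theorem \ref{thm: mmp}(2), $\omega$ has a transform in $H^{1,1}$ on each model. By Lemma \ref{lem: repolarize} and Theorem \ref{thm: mmp}(1), each model has finitely many $(D+\epsilon\omega)$-negative extremal rays. So the nef threshold is attained on one of them, and the program can be run.

The nef thresholds of $D$ with respect to $\omega$ all exceed $\epsilon$. Hence these programs are exactly the $D$-MMPs with scaling of $\omega$. By Theorem \ref{thm: term}, each of them ends with a Mori fiber space.
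\end{proof}

\end{document}
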